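# Kazhdan–Lusztig polynomials and character formulae for the real supergroup $GL(m|n,\mathbb R)$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The search for the irreducible characters of the classical Lie superalgebras began with Kac [Kac]. The finite dimensional case was settled by Serganova [Se] for $\mathfrak{gl}(m|n)$ and by Penkov and Serganova [PS] for $\mathfrak q(n)$. Brundan [B1, B2] expressed both answers through canonical bases, and predicted that such bases control all of category $\mathcal O$. For $\mathfrak{gl}(m|n)$ this was confirmed in [CLW, BLW], and it has since been carried over to finite $W$-superalgebras [CW]. For $\mathfrak q(n)$ the prediction has to be modified, as Tsuchioka found; see [CKW, BD].

For Lie algebras, Kazhdan–Lusztig theory goes on from category $\mathcal O$ to the irreducible characters of real reductive groups [Vo, LV]. In this article we take that step for a supergroup. We compute the characters of all irreducible admissible representations of $GL(m|n,\mathbb R)$, with no restriction on the atypicality.

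These representations are classified by Kac induction [CM], and they have Casselman–Wallach globalizations [Al]. The typical ones reduce to the even group, but I know of no earlier determination of the characters in general. The known proofs for category $\mathcal O$ do not apply: super duality needs one factor of the even group to act locally finitely, and [BLW] needs a tensor product categorification with a highest weight structure.

The answer involves a quantum group of *affine* type $D$. We compare Harish-Chandra modules with modules over its quiver Hecke algebra, by deforming both categories and translating to the most singular block. This method descends from Soergel [So]. Its categorical form is due to Losev and Webster [LW], and Bezrukavnikov and Vilonen [BV] use a related functor for quasi-split groups. For $n=0$, the appearance of finite type $D$ is to be expected from [ABV] and the link between symmetric varieties and type $D$ quivers [KR].

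To state the result, put $\chi(a,+)(x)=x^a$ and $\chi(a,-)(x)=\operatorname{sgn}(x)x^a$ for $a\in\mathbb Z$. Write $\times$ for normalized induction from upper triangular parabolics. For $a>b$, let $D(a,b)$ be the discrete series representation of $GL(2,\mathbb R)$ contained in both $\chi(a,+)\times\chi(b,-)$ and $\chi(a,-)\times\chi(b,+)$.

A *symbol* is either a pair $(a,\eta)$ with $\eta=\pm$, of size one, or a set $\{a,b\}$ of two distinct integers, of size two. Its integers are called *exponents*. For a multiset $\gamma$ of symbols, let $I(\gamma)$ be the product of the corresponding representations, in weakly decreasing order of average exponent. A *parameter* $\gamma=(\gamma_0|\gamma_1)$ consists of a multiset $\gamma_0$ of *even* symbols of total size $m$ and a multiset $\gamma_1$ of *odd* symbols of total size $n$.

Let $\mathfrak g=\mathfrak{gl}(m|n)=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$. The *standard module* is
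$$M(\gamma)=U(\mathfrak g)\otimes_{U(\mathfrak g_0\oplus\mathfrak g_1)}\Big(I(\gamma_0)|\det|^{\frac{m-1}2}\boxtimes I(-\gamma_1)|\det|^{\frac{n+1}2-m}\Big),$$
where $-\gamma_1$ has its exponents negated. It has a unique irreducible quotient $L(\gamma)$. Up to parity, these are all the irreducible Harish-Chandra modules with integral exponents. Tensoring with the Berezinian adds $1$ to every exponent, so we lose nothing by assuming the exponents to be non-negative.

Let $\Gamma$ be the following Dynkin diagram, of type $D^{(1)}_{N+3}$.

```
 ℓ+                      r+
   \                    /
    0 — 1 — ⋯ — (N−1)
   /                    \
 ℓ−                      r−
```

To a symbol with exponents in $[0,N]$ we attach a positive root:

- an even symbol $(a,\eta)$ gives $\alpha_{\ell_\eta}+\alpha_0+\dots+\alpha_{a-1}$;
- an odd symbol $(b,\eta)$ gives $\alpha_{r_\eta}+\alpha_{N-1}+\dots+\alpha_b$;
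- a symbol $\{a,b\}$ gives the sum of the roots of $(a,+)$ and $(b,-)$.

A parameter thus becomes a Kostant partition. Let $p_{\gamma,\delta}(q)\in\mathbb N[q]$ be the coefficient of the PBW monomial indexed by $\gamma$ in the canonical basis element indexed by $\delta$, for the convex order of §2-b.

**Main Theorem.** *Let $\delta$ be a parameter with exponents in $[0,N_0]$, and let $N\ge\max(2,N_0+m+n)$. For every parameter $\gamma$,*
$$[M(\gamma):L(\delta)]=\begin{cases}p_{\gamma,\delta}(1)&\text{if all exponents of }\gamma\text{ lie in }[0,N],\\ 0&\text{otherwise.}\end{cases}$$

Inverting this matrix gives the character of $L(\delta)$. The theorem comes from an equivalence of categories (Theorem 5.8), and it extends to arbitrary complex exponents (Theorem 5.10).

Section 2 sets up the canonical basis. Section 3 proves a uniqueness theorem for categorical actions with deformed principal series. Its hypotheses are checked for quiver Hecke algebras in Section 4 and for Harish-Chandra modules in Section 5, where the character formulae are deduced.

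*Notation.* We work over $\mathbb C$. The vertices in $I=\{0,\dots,N-1\}$ are called *inner*, and the other four *outer*. The letter $i$ always denotes an inner vertex.

## 2. Canonical bases

**§2-a. The algebra $\mathbf U$.** Let $\mathfrak n$ be the Lie algebra with one generator $f_j$ for each vertex of $\Gamma$, subject to the Serre relations. Let $\mathfrak u$ be the ideal generated by the outer generators, and put
$$\mathbf U=U(\mathfrak n)\Big/\sum_{i\in I}f_iU(\mathfrak n)\cong U(\mathfrak u).$$
We identify a word $j_1\cdots j_d$ with the monomial $f_{j_1}\cdots f_{j_d}$.

Right multiplication by $f_i$ is the derivation $F_i=[?,f_i]$ of $U(\mathfrak u)$. It is part of the adjoint action of the Levi subalgebra $\mathfrak{sl}_{N+1}$, whose Chevalley generators we denote by $E_i,F_i$. For symbols of size one, set
$$v_{(a,\eta)}=F_{a-1}\cdots F_0f_{\ell_\eta}\ \ \text{(even)},\qquad v_{(b,\eta)}=F_b\cdots F_{N-1}f_{r_\eta}\ \ \text{(odd)}.\tag{2.1}$$
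These elements generate $\mathfrak u$. They span two copies of the natural $\mathfrak{sl}_{N+1}$-module and two copies of its dual. Accordingly we say that $F_i$ *moves* an even exponent from $i$ to $i+1$, and an odd exponent from $i+1$ to $i$. The operator $E_i$ makes the reverse moves.

The even $v$'s generate a subalgebra $\mathfrak u_\ell$, which is the nilradical of a parabolic in type $D_{N+2}$. It is two-step nilpotent, with relations
$$[v_{(a,\eta)},v_{(b,\eta)}]=0,\qquad [v_{(a,+)},v_{(b,-)}]=-[v_{(b,+)},v_{(a,-)}].\tag{2.2}$$
The odd $v$'s generate a similar subalgebra $\mathfrak u_r$.

The graded dual $\mathbf U^*$ is a commutative algebra. We let $E_i,F_i$ act on it as the transposes of $F_i,E_i$; they act by derivations. For a symbol $x$ of size one, let $f_x\in\mathbf U^*$ be dual to $v_x$.

For exponents $a,b$ of the same parity, let $f_{a,b}$ take the value $1$ on the two products $v_{(b,\eta)}v_{(a,-\eta)}$ and $0$ on all other products of $v$'s. This is consistent with (2.2), and $f_{a,a}=f_{(a,+)}f_{(a,-)}$. Put $f_{\{a,b\}}=f_{a,b}$, where $a>b$ for an even symbol and $a<b$ for an odd one. Finally put $f_\gamma=\prod_{x\in\gamma}f_x$.

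A *sequence* $\sigma=(\sigma_1,\dots,\sigma_{m+n})$ is a list of symbols of size one with exponents in $[0,N]$, the first $m$ even and the last $n$ odd. Write its exponents as $(a_1,\dots,a_m|b_1,\dots,b_n)$. We call $\sigma$

- *initial* if its exponents are $(0,\dots,0|N,\dots,N)$;
- *special* if $a_m<\dots<a_1<b_1<\dots<b_n$.

Put $v_\sigma=v_{\sigma_1}\cdots v_{\sigma_{m+n}}$. Forgetting the order makes a sequence into a parameter.

**Lemma 2.3.** (i) *The element $F_if_\gamma$ is the sum of the $f_{\gamma'}$ over all ways of obtaining $\gamma'$ from $\gamma$ by an $F_i$-move of one exponent. The same holds for $E_i$. Here $\{a,a\}$ is read as the two symbols $(a,+),(a,-)$.*

(ii) *If $\sigma$ is special, then $\langle v_\sigma,f_\gamma\rangle$ is $1$ for $\gamma=\sigma$ and $0$ otherwise.*

*Proof.* By definition, the $f_{a,b}$ transform like a tensor product of two vectors. This gives (i).

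The $v$'s are primitive. So $\langle v_\sigma,f_\gamma\rangle$ is a sum over the ways of distributing the factors of $v_\sigma$, in order, among the factors of $f_\gamma$. Each $f_{\{a,b\}}$ vanishes on the ordered pairs that arise from a special sequence. This gives (ii). ∎

**§2-b. PBW bases.** For a positive root, let $\ell$, $r$, $h$ be the sums of its coefficients at the left outer, right outer and inner vertices. Declare the roots with $\ell=r=0$ to be the largest. Order the others by $\ell/(\ell+r)$, and then by $h/(\ell+r)$. Break the remaining ties with a generic slope function. This is a convex order.

We use the following facts from [M], where they are proved for every convex order.

1. The algebra $U_q(\mathfrak n)$ has a PBW basis $\{X_\pi\}$ indexed by root partitions. These are weakly decreasing lists of positive roots, with extra partition data at the imaginary root. At $q=1$, $X_\pi$ is an ordered product of divided powers of Chevalley root vectors and a polynomial in imaginary root vectors.

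2. The canonical basis can be indexed so that, for a certain partial order,
$$b_\pi=\sum_{\pi'\ge\pi}p_{\pi',\pi}(q)X_{\pi'},\qquad p_{\pi,\pi}=1,\quad p_{\pi',\pi}\in\mathbb N[q].\tag{2.4}$$

3. The dual root vectors are the characters of the cuspidal modules of the quiver Hecke algebra. The dual canonical basis element $b_\pi^*$ is the character of the head of the ordered product of the (semi)cuspidal modules for $\pi$. In particular, all of these are non-negative on words. Also $b^*_\pi$ is positive on the concatenation of words occurring in these factors.

From now on we set $q=1$. The $X_\pi$ for which $\pi$ has no part with $\ell=r=0$ give a basis of $\mathbf U$. The other $X_\pi$ map to zero.

**Lemma 2.5.** *The $X_\gamma$, for parameters $\gamma$ of all sizes, form a basis of $U(\mathfrak u_\ell)U(\mathfrak u_r)$. The element $f_\gamma$ is dual to $X_\gamma$ in the PBW basis, so $\langle b_\pi,f_\gamma\rangle=p_{\gamma,\pi}(1)$.*

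*Proof.* The symbols correspond exactly to the roots of $\mathfrak u_\ell$ and $\mathfrak u_r$, and the roots of $\mathfrak u_\ell$ come first. This proves the first statement.

At $q=1$, the dual of $X_\gamma$ is the product of the dual root vectors, so it suffices to treat a single symbol. Size one is clear. For an even symbol $\{a,b\}$ with $a>b$, the PBW monomials of that weight in $\mathbf U$ are, up to sign,
$$v_{(a,+)}v_{(b,-)},\qquad v_{(a,-)}v_{(b,+)},\qquad [v_{(b,-)},v_{(a,+)}].$$
The functional $f_{a,b}$ takes the values $0,0,1$ on them. So it is the dual root vector up to sign. The sign is $+$, because $f_{a,b}$ takes the value $1$ on the word $\ell_-0\cdots(b-1)\,\ell_+0\cdots(a-1)$. Odd symbols are handled symmetrically. ∎

**Example 2.6.** Take $(m|n)=(2|1)$ and $\delta=((a,+),(a,-)\,|\,(a,+))$. Write $x_a,y_a$ for the even $v_{(a,\pm)}$, and $w_a$ for the odd $v_{(a,+)}$. Then
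$$b_\delta=F_a(x_ay_aw_{a+1})=x_ay_aw_a+x_{a+1}y_aw_{a+1}+x_ay_{a+1}w_{a+1}.$$
By the Main Theorem, $L(\delta)$ occurs in exactly four standard modules, once in each. One is $M(\delta)$. The others have odd symbol $(a+1,+)$, and are induced from $\chi(a+1,+)\times\chi(a,-)$, from $\chi(a+1,-)\times\chi(a,+)$, and from $D(a+1,a)$.

## 3. A uniqueness theorem

**§3-a. Pro-objects.** Let $\mathcal C$ be a $\mathbb C$-linear abelian category with objects of finite length and finite dimensional morphism spaces. In the category of its pro-objects, each irreducible $L$ has a projective cover $P(L)$, and $\dim\operatorname{Hom}(P(L),M)=[M:L]$ for $M\in\mathcal C$.

Let $(Z,\mathfrak m)$ be a power series ring acting on a pro-object $M$. Call $M$ *flat* if $\overline M=M/\mathfrak mM$ lies in $\mathcal C$, and $M$ is the limit of the $M/\mathfrak m^kM$, each flat over $Z/\mathfrak m^k$. In that case $\operatorname{Hom}(P(L),M)$ is a finite free $Z$-module, with reduction $\operatorname{Hom}(P(L),\overline M)$. Exact functors preserve flatness.

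A *categorical action* means an integrable 2-representation of $\mathfrak{sl}_{N+1}$ in the sense of [R1]. It includes biadjoint exact functors $E_i,F_i$, and an endomorphism $y$ of each $F_i$. These extend to pro-objects and preserve projectives. We write $\Theta$ for an arbitrary composite of the $E_i$ and $F_i$, and $\Theta^*$ for its adjoint.

We will use the following theorem of Rouquier; see [R1, §5.1] and [R2, §4].

**Theorem 3.1.** *Let $P$ be an object of weight $\lambda$ in an idempotent complete additive category with a categorical action. Suppose that $E_iP=0$ for all $i$, and that $Z=\operatorname{End}(P)$ is commutative. Then $y$ satisfies a unique monic polynomial of degree $\langle h_i,\lambda\rangle$ over $Z$ on $F_iP$. The 2-representation generated by $P$ is $Z$-linear. It is determined, up to an equivalence preserving $P$, by $Z$ and these polynomials.*

**§3-b. Models.** Put $A=\mathbb C[[s_1,\dots,s_{m+n}]]$. The *content* $\xi$ of a sequence records the number of entries of each parity and sign. Let $Z_\xi$ be the ring of power series in four sets of variables of these sizes, symmetric in each set. A sequence of content $\xi$ determines an embedding $Z_\xi\subseteq A$, which makes $A$ a finite free $Z_\xi$-module.

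**Definition 3.2.** A *model* is a category $\mathcal C$ as above with a categorical action, together with an $A$-flat pro-object $\Delta(\sigma)$ for every sequence $\sigma$. The following conditions are required.

**(M1)** $F_i\Delta(\sigma)$ has a filtration stable under $A$ and $y$, with one subquotient for each entry $j$ that $F_i$ can move. The indices $j$ increase from bottom to top. The $j$th subquotient is $\Delta(\sigma')$, where $\sigma'$ results from the move, and $y$ acts on it as $s_j$.

**(M2)** For each content $\xi$ there is a projective pro-object $P_\xi$, killed by all $E_i$ and flat over $\operatorname{End}(P_\xi)=Z_\xi$. The reductions $\overline P_\xi$ are irreducible and pairwise non-isomorphic. For initial $\sigma$ of content $\xi$, we have $\Delta(\sigma)\cong A\otimes_{Z_\xi}P_\xi$.

**(M3)** $\Delta(\sigma)$ is projective when $\sigma$ is special.

Let $\mathcal Q$ consist of the summands of finite sums of objects $\Theta P_\xi$. Let $\mathcal P$ consist of the summands of finite sums of objects $\Theta\Delta(\sigma)$ with $\sigma$ special.

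By (M1), the polynomial of Theorem 3.1 for $F_iP_\xi$ is $\prod_{j\le m}(y-s_j)$ if $i=0$, is $\prod_{j>m}(y-s_j)$ if $i=N-1$, and is $1$ otherwise. All composition factors of $P_\xi$ are $\overline P_\xi$. So by adjunction there are no morphisms in $\mathcal Q$ between objects of different contents. Hence *the 2-representation $\mathcal Q$ is the same for all models.*

**§3-c. Recovering $\mathcal P$ from $\mathcal Q$.** Let $\sigma$ be special, and let $\sigma^\circ$ be the initial sequence with the same signs. Pass from $\sigma^\circ$ to $\sigma$ by moving the first entry all the way, then the second, and so on. Suppose that step $k$ moves entry $j_k$ using $F_{i_k}$, for $k=1,\dots,d$. Put
$$T=\Theta\Delta(\sigma),\qquad Q=\Theta F_{i_d}\cdots F_{i_1}\Delta(\sigma^\circ)\in\mathcal Q.$$
Let $y_k$ be the endomorphism of $Q$ induced by $y$ on $F_{i_k}$.

**Lemma 3.3.** *The object $T$ is the joint kernel in $Q$ of the endomorphisms $y_k-s_{j_k}$, and $Q/T$ is flat. Moreover, there is a morphism $Q\to T$ whose restriction to $T$ is multiplication by a non-zero element of $Z_\xi$.*

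*Proof.* Since $\Theta$ is exact, we may assume that it is the identity. Iterating (M1) filters $Q$ by flat subquotients indexed by the possible lists $(j_1',\dots,j_d')$ of moved entries. On such a subquotient, $y_k$ acts as $s_{j'_k}$.

Because $\sigma$ is special, no entry before $j_k$ can be moved at step $k$. So the bottom subquotient is $\Delta(\sigma)$, indexed by $(j_1,\dots,j_d)$. On every other subquotient, some $y_k-s_{j_k}$ acts as a non-zero element of $A$, hence injectively. This proves the first sentence.

For each other subquotient, choose $k$ with $j'_k\ne j_k$. The product of the corresponding endomorphisms $y_k-s_{j'_k}$ maps $Q$ into $T$. It acts on $T$ as a non-zero element of $A$. That element divides a non-zero element of $Z_\xi$, which finishes the proof. ∎

For a pro-object $M$, let $\mathbb VM$ be the functor $\operatorname{Hom}(?,M)$ on $\mathcal Q$.

**Lemma 3.4.** *The functor $\mathbb V$ is fully faithful on $\mathcal P$.*

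*Proof.* Take $T_1\subseteq Q_1$ and $T_2\subseteq Q_2$ as in Lemma 3.3, of the same weight. Let $\xi$ be the content for $T_2$. Put $Z=Z_\xi$, and take reductions modulo its maximal ideal $\mathfrak m$.

First we claim that $\mathbb VL\neq0$ for each irreducible subobject $L$ of $\overline T_2$. Since $Q_2/T_2$ is flat, $\overline T_2$ embeds in $\overline Q_2$. The latter is a sum of copies of some $\Theta'\overline P_\xi$. So there is a non-zero map $\Theta'^*L\to\overline P_\xi$, and $\overline P_\xi$ is a composition factor of $\Theta'^*L$. Hence $\operatorname{Hom}(\Theta'P_\xi,L)\ne0$, proving the claim.

By (M3), $H=\operatorname{Hom}(T_1,T_2)$ is a finite free $Z$-module, with reduction $\operatorname{Hom}(T_1,\overline T_2)$. The claim shows that $\mathbb V$ kills no non-zero element of this reduction. If the two contents differ, then $\mathbb VT_1$ and $\mathbb VT_2$ have disjoint supports in $\mathcal Q$. In that case $H=0$ and we are done.

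Suppose the contents agree. Evaluate the $\mathbb VT_j$ on an additive generator of the part of $\mathcal Q$ of this weight and content. They become finite free $Z$-modules. The map
$$H\longrightarrow\operatorname{Hom}_Z(\mathbb VT_1,\mathbb VT_2)$$
is injective modulo $\mathfrak m$. So it is injective, and its image is a direct summand.

Let $\varphi:\mathbb VT_1\to\mathbb VT_2$ be a natural transformation. Let $g:Q_1\to T_1$ restrict to $c\in Z\setminus\{0\}$ on $T_1$, as in Lemma 3.3. By Yoneda's lemma, $\varphi\circ\mathbb Vg$ comes from a morphism $Q_1\to T_2$. Restricting to $T_1$ shows that $c\varphi$ lies in the image of $H$. As this image is a direct summand, it contains $\varphi$. ∎

The use of the special fibre in this proof follows Rouquier's theory of faithful covers [R3].

**Theorem 3.5.** *For any two models there is an equivalence $\mathcal P\simeq\mathcal P'$ sending $\Theta\Delta(\sigma)$ to $\Theta\Delta'(\sigma)$, for all $\Theta$ and all special $\sigma$.*

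*Proof.* Identify $\mathcal Q$ with $\mathcal Q'$. By Lemma 3.3, both $\mathbb V\Theta\Delta(\sigma)$ and $\mathbb V\Theta\Delta'(\sigma)$ are the joint kernel of the same endomorphisms of $\mathbb VQ$. Now apply Lemma 3.4. ∎

## 4. Quiver Hecke algebras

**§4-a. The category $\mathcal C'$.** Let $R=\bigoplus_\beta R(\beta)$ be the quiver Hecke algebra of $\Gamma$ [KL, R1]. Its parameters are $Q_{jk}(u,v)=\pm(u-v)$ for adjacent vertices, with signs given by an orientation. Write $\psi_k$ for the crossings and $\circ$ for the convolution product.

By [VV, R2], the indecomposable self-dual graded projective modules correspond to the canonical basis. Their endomorphism algebra is non-negatively graded and semisimple in degree zero.

Let $\mathcal C'$ be the category of finite dimensional $R$-modules with nilpotent dots in which no word begins with an inner letter. It is closed under $\circ$. It is the union of the module categories of the cyclotomic quotients $R^\Lambda$, where $\Lambda$ is zero at the inner vertices and tends to infinity at the outer ones.

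By Kang and Kashiwara [KK], together with [R2], each of these module categories has a categorical action, with $E_i$ given by restriction. They also prove that for an $R^\Lambda(\beta)$-module $M$ there is a natural, $y$-equivariant exact sequence [KK, §4]
$$0\longrightarrow\mathbb C[y]\circ M\xrightarrow{\ \rho_M\ }M\circ\mathbb C[y]\longrightarrow F_iM\longrightarrow0.\tag{4.1}$$
Here $\mathbb C[y]=R(\alpha_i)$, and $\rho_M(1\boxtimes x)=\psi_1\cdots\psi_d(x\boxtimes1)$, where $d$ is the height of $\beta$. This is independent of $\Lambda$. So $\mathcal C'$ has a categorical action.

The complexified split Grothendieck group of projective pro-objects of $\mathcal C'$ is $\mathbf U$, with the action of §2-a. The indecomposable ones $P'(\pi)$ have classes $b_\pi$. By fact 3 of §2-b, such a $\pi$ has no part with $\ell=r=0$.

The formula for $\rho$ gives $\rho_{M\circ M'}=(M\circ\rho_{M'})(\rho_M\circ M')$. Both factors are injective, so we obtain a natural, $y$-equivariant exact sequence
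$$0\longrightarrow F_iM\circ M'\longrightarrow F_i(M\circ M')\longrightarrow M\circ F_iM'\longrightarrow0.\tag{4.2}$$
A Leibniz rule of this kind appears in Vera's work [Ve].

**§4-b. The model.** For a symbol $x$ of size one, let $S(x)$ be the module $\mathbb C[[z]]$ concentrated on a single word. That word is $\ell_\eta0\cdots(a-1)$ for even $x=(a,\eta)$, and $r_\eta(N-1)\cdots b$ for odd $x=(b,\eta)$. Every dot acts as $z$, and every crossing acts as zero.

These are the indecomposable projectives with just one outer letter. Indeed, any other arrangement of the letters lets an inner letter commute to the front, and the relations $\psi_k^2=0$ identify the dots. Thus $F_iS(x)=S(x')$, with $y$ acting as $z$, if $F_i$ moves $x$ to $x'$. Otherwise $F_iS(x)=0$.

Put $\Delta'(\sigma)=S(\sigma_1)\circ\dots\circ S(\sigma_{m+n})$, completed, with $s_j$ acting as $z$ on the $j$th factor.

**Lemma 4.3.** *This is a model. For special $\sigma$, the class of $\Delta'(\sigma)$ is $v_\sigma$.*

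*Proof.* Condition (M1) follows from (4.2). The outer vertices are pairwise non-adjacent. So if $\beta$ is supported on them, $R(\beta)$ is a matrix algebra over a tensor product of four rings of symmetric polynomials. This gives (M2).

For an outer vertex $\omega$, completed convolution on the right with $R(\alpha_\omega)$ preserves the pro-objects of $\mathcal C'$. It is left adjoint to an exact restriction functor, so it preserves projectives.

Let $\sigma$ be special. Starting from the unit object, append the outer letter of $\sigma_1$, and move it to its exponent by functors $F_i$. Then do the same for $\sigma_2$, and so on. At each step only the last entry can be moved. So (4.2) shows that the result is $\Delta'(\sigma)$, which is therefore projective. The same computation in $\mathbf U$ gives its class. ∎

**Lemma 4.4.** *The class of every object of $\mathcal P'$ lies in the span $\mathbf U_0$ of the elements $\Theta v_\sigma$ with $\sigma$ special.*

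*Proof.* Let $P(L)\in\mathcal P'$ be indecomposable. We use induction on the number of letters in its weight.

Suppose first that $E_iL=0$ for all $i$. The commutation relations let us apply all the $E$'s before the $F$'s. So $L$ is a quotient of $E_{i_1}\cdots E_{i_k}\Delta'(\sigma)$ for some special $\sigma$.

Cut $[0,N]$ into an initial segment containing the even exponents of $\sigma$ and a final segment containing the odd ones. (If $m$ or $n$ is zero, take one segment to be empty.) The vertex at the cut does not occur in the weight of $\Delta'(\sigma)$, hence not in that of $L$. So the weight space of $\mathbf U$ containing $[P(L)]$ is spanned by elements $v_\tau$, where $\tau$ has its even exponents in the first segment and its odd exponents in the second.

Now recall that for $\dim W\geq m$, the $\mathfrak{sl}(W)$-module $W^{\otimes m}$ is generated by any tensor product of $m$ distinct basis vectors. Apply this to both segments. It shows that $v_\tau$ lies in the submodule generated by $v_{\sigma'}$, where $\sigma'$ has the exponents of $\sigma$ and the signs of $\tau$. Hence $[P(L)]\in\mathbf U_0$.

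Otherwise, choose $i$ with $\varepsilon=\varepsilon_i(L):=\max\{k\mid E_i^kL\ne0\}>0$. By [CR, Proposition 5.20], $E_i^\varepsilon L$ is a sum of copies of one irreducible $L'$, and $L'$ determines $L$ among the irreducibles with $\varepsilon_i=\varepsilon$. By adjunction, $P(L')$ is a summand of $E_i^\varepsilon P(L)$. So it lies in $\mathcal P'$, and its class lies in $\mathbf U_0$ by induction.

Also by adjunction, $F_i^\varepsilon P(L')$ is a sum of at least one copy of $P(L)$ and of objects $P(L'')$ with $\varepsilon_i(L'')>\varepsilon$. Descending induction on $\varepsilon$ completes the proof. ∎

## 5. Character formulae

**§5-a. Harish-Chandra modules.** Let $K=O(m)\times O(n)$. Let $\mathcal H$ be the category of $(\mathfrak g,K)$-supermodules that have finite length over $(\mathfrak g_0,K)$, with parity given by the action of $(1,-1)\in K$. Every irreducible Harish-Chandra supermodule lies in $\mathcal H$ up to a change of parity.

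For a $(\mathfrak g_0,K)$-module $S$, put $\operatorname{Kac}(S)=U(\mathfrak g)\otimes_{U(\mathfrak g_0\oplus\mathfrak g_1)}S$. The element $\operatorname{diag}(1_m,0_n)$ grades each object of $\mathcal H$ by generalized eigenspaces. The top degree of an irreducible object is an irreducible $(\mathfrak g_0,K)$-module $S$, and the object is the unique irreducible quotient of $\operatorname{Kac}(S)$; cf. [CM]. With the Langlands classification [Kn], this gives the modules $L(\gamma)$ of the introduction. Until §5-e we only consider integral exponents.

The central character of $M(\gamma)$ is equivalent to the datum
$$\operatorname{wt}(\gamma)=\sum_{a\text{ even}}\epsilon_a-\sum_{b\text{ odd}}\epsilon_b,$$
where the sums run over the exponents. Thus $\mathcal H=\bigoplus_\mu\mathcal H_\mu$. Call $\gamma$ *typical* if there is no cancellation in this sum. Initial and special sequences are typical.

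**Lemma 5.1.** *If $\gamma$ is typical, then $\operatorname{Kac}$ is an equivalence from the $(\mathfrak g_0,K)$-modules with the corresponding generalized infinitesimal character to $\mathcal H_{\operatorname{wt}(\gamma)}$.*

*Proof.* The weight determines the exponents, so all irreducibles in $\mathcal H_{\operatorname{wt}(\gamma)}$ have the same top degree. Taking this degree is an exact functor that kills no irreducible. It is right adjoint to $\operatorname{Kac}$, and the unit of the adjunction is an isomorphism. Hence so is the counit. ∎

Let $V=\mathbb C^{m|n}$. The functors $?\otimes V$ and $?\otimes V^*$, with the Casimir tensor $\Omega$ and the flip, make $\mathcal H$ a module category over the degenerate Heisenberg category of central charge zero. By [BSW, Theorem A], this yields a categorical action. Here $F_i$ is the generalized $i$-eigenspace of $\Omega$ on $?\otimes V$, and $y=\Omega-i$. We rescale the crossings to match the orientation chosen in §4-a.

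**§5-b. Deformed principal series.** For a sequence $\sigma$, form the principal series of $GL(m,\mathbb R)\times GL(n,\mathbb R)$ induced from its entries *in the given order*, with the normalization used for $M(\gamma)$. Deform it over $A$ by adding $s_j$ to the $j$th exponent. Let $\Delta(\sigma)$ be the result of applying $\operatorname{Kac}$. It is an $A$-flat pro-object of $\mathcal H$.

**Lemma 5.2.** *Condition (M1) holds. The object $E_i\Delta(\sigma)$ has a similar filtration, with the indices decreasing from bottom to top. Moreover, $E_i$ and $F_i$ act on the classes $[M(\gamma)]$ by the rule of Lemma 2.3(i).*

*Proof.* The standard flag of $V$ is stable under the upper triangular Borel subalgebra. Apply the tensor identity to Kac induction and to parabolic induction. It filters $\Delta(\sigma)\otimes V$ so that the $j$th subquotient from the bottom has its $j$th exponent raised by one if $j\le m$, and lowered by one if $j>m$. For $V^*$, both the moves and the order are reversed.

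Put $\kappa=(m-n-1)/2$. The quadratic Casimir element $C$ acts on $V$ as $m-n$, and on $\Delta(\sigma)$ as
$$\sum_{j\le m}(a_j+s_j+\kappa)^2-\sum_{j\le n}(b_j+s_{m+j}+\kappa)^2+\text{const}.$$
We have $2\Omega=C-C\otimes1-1\otimes C$. So $\Omega$ preserves the filtration. It acts on the subquotients as $a_j+s_j$ and $b_j-1+s_{m+j}$ respectively. This proves the statements about $\Delta(\sigma)$.

For $M(\gamma)$, argue in the same way. The only further input is the identity
$$[D(a,b)\otimes\mathbb C^2]=[D(a+1,b)]+[D(a,b+1)]$$
and its dual, where $D(a,a)=\chi(a,+)\times\chi(a,-)$. ∎

**Lemma 5.3.** *Condition (M2) holds.*

*Proof.* The condition $E_iP_\xi=0$ holds for reasons of weight. By Lemma 5.1, the rest is a statement about the even group. We treat the factor $GL(m,\mathbb R)$; the product is handled in the same way.

Let $\mathfrak p\supseteq\mathfrak a$ be the symmetric and the diagonal matrices, and let $B=\{\pm1\}^m$. Put
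$$Y_k=U(\mathfrak{gl}_m)\otimes_{U(\mathfrak{so}_m)}\Lambda^k\mathbb C^m.$$
This $(\mathfrak{gl}_m,O(m))$-module represents the exact functor $\operatorname{Hom}_{O(m)}(\Lambda^k\mathbb C^m,?)$.

The associated graded space of $\operatorname{Hom}(Y_{k'},Y_k)$ consists of the equivariant polynomial maps $\mathfrak p\to\operatorname{Hom}(\Lambda^{k'}\mathbb C^m,\Lambda^k\mathbb C^m)$. Such a map is determined by its restriction to $\mathfrak a$, where its values commute with $B$. The $B$-weights of $\Lambda^k\mathbb C^m$ are the characters with exactly $k$ non-trivial components. Each occurs once, and $S_m$ permutes them transitively. It follows that $\operatorname{Hom}(Y_{k'},Y_k)=0$ for $k'\neq k$.

For $k'=k$, evaluation on one weight line embeds the associated graded algebra in $\mathbb C[\mathfrak a]^{S_{m-k}\times S_k}$. This embedding is onto: use the maps $x\mapsto\Lambda^k(1+tx)$ and $x\mapsto\operatorname{tr}x^j$.

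A principal series with $k$ non-trivial signs contains $\Lambda^k\mathbb C^m$ exactly once. The action of $\operatorname{End}(Y_k)$ on this multiplicity line is polynomial in the exponents, and its leading term is the embedding just described. It is invariant under $S_{m-k}\times S_k$, because generic principal series are unchanged by permuting their characters. Hence $\operatorname{End}(Y_k)$ is the ring of these invariant polynomials.

Let $P$ be the completion of $Y_k$ at the point given by the initial exponents. It is a projective pro-object with $\operatorname{End}(P)=Z_\xi$.

The irreducible modules with this infinitesimal character are the principal series $I_{k'}$ with $k'$ non-trivial signs, for $0\le k'\le m$. They are irreducible because they are unitarily induced up to a twist [Kn]. Since $I_{k'}$ contains $\Lambda^{k'}\mathbb C^m$, the vanishing above shows that $I_k$ is the only composition factor of $P$.

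So $\operatorname{Hom}(P,?)$ is an equivalence from the modules with all composition factors $I_k$ to the $Z_\xi$-modules of finite length. It sends $P$ to $Z_\xi$, and the deformed principal series to $A$. This proves (M2). ∎

**Lemma 5.4.** *If $\sigma$ is special, then $\Delta(\sigma)$ is the projective cover of $L(\sigma)$. Also $[M(\gamma):L(\sigma)]$ is $1$ for $\gamma=\sigma$ and $0$ otherwise.*

*Proof.* By Lemma 5.1 we may again work with the even group. There the inducing exponents $\nu$ are strictly dominant. Let $\mathfrak n_0$ be the upper triangular nilradical, and let $M$ have the generalized infinitesimal character $-\nu$ of the contragredient.

We recall two facts from [Wa, Chapters 3–4]. The normalized exponents of $M/\mathfrak n_0M$ are permutations of $-\nu$. Also, the functor $M\mapsto\varprojlim M/\mathfrak n_0^kM$ is exact.

The exponents of $\mathfrak n_0^kM/\mathfrak n_0^{k+1}M$ are obtained from those of $M/\mathfrak n_0M$ by adding $k$ positive roots. For $k>0$, none of them equals the antidominant weight $-\nu$. So the functor $M\mapsto(M/\mathfrak n_0M)_{-\nu}$ is exact, where the subscript denotes a generalized weight space.

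By Casselman's Frobenius reciprocity, the contragredient of the deformed principal series is therefore an injective ind-object. So $\Delta(\sigma)$ is projective. Its reduction is $M(\sigma)$, whose head is $L(\sigma)$.

Every constituent of a standard module other than its head has a strictly smaller Langlands exponent [BW, IV.4.13]. The Langlands exponent of $\sigma$ dominates that of every parameter with the same infinitesimal character. This gives the last statement. ∎

We have now shown that $\mathcal H$ is a model. Write $P(\delta)$ for the projective cover of $L(\delta)$.

**Lemma 5.5.** *If $\delta$ has exponents in $[0,N_0]$ and $N\ge N_0+m+n$, then $P(\delta)\in\mathcal P$.*

*Proof.* By Casselman's subrepresentation theorem and duality, $L(\delta)$ is a quotient of $\Delta(\tau)$ for some sequence $\tau$ with the same exponents as $\delta$. Let $\sigma$ be the special sequence with the signs of $\tau$ and with exponents
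$$(N_0+m,\dots,N_0+1\,|\,N_0+m+1,\dots,N_0+m+n).$$

First lower the even entries of $\sigma$ to those of $\tau$ by functors $E_i$, treating them in the order $m,\dots,1$. At each step the entry being moved is the first movable one. Then lower the odd entries by functors $F_i$, in the order $m+1,\dots,m+n$. At each step the entry being moved is the last movable one.

By Lemma 5.2, every step passes to the top subquotient. So $\Delta(\tau)$, and hence $L(\delta)$, is a quotient of the projective object $\Theta\Delta(\sigma)$ for some $\Theta$. ∎

**§5-c. Proof of the Main Theorem.** Put $f_\gamma=0$ if $\gamma$ has an exponent outside $[0,N]$. No $E_i$ or $F_i$ moves such an exponent. For special $\sigma$, Lemmas 5.4, 5.2 and 2.3 give
$$\dim\operatorname{Hom}(\Theta\Delta(\sigma),M(\gamma))=[\Theta^*M(\gamma):L(\sigma)]=\langle v_\sigma,\Theta^*f_\gamma\rangle=\langle\Theta v_\sigma,f_\gamma\rangle.\tag{5.6}$$

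Let $\mathcal T$ be the finite set of parameters with exponents in $[0,N_0]$. By Lemma 5.5 and Theorem 3.5, the projective $P(\delta)$ corresponds to some $P'(\pi(\delta))$ for each $\delta\in\mathcal T$. The map $\pi$ is injective.

By Lemma 4.4, $b_{\pi(\delta)}$ is a linear combination of the classes $\Theta v_\sigma$. The equivalence transports this relation to the split Grothendieck group of $\mathcal P$. So (5.6) and Lemma 2.5 give
$$[M(\gamma):L(\delta)]=\langle b_{\pi(\delta)},f_\gamma\rangle,\tag{5.7}$$
which equals $p_{\gamma,\pi(\delta)}(1)$ when the exponents of $\gamma$ lie in $[0,N]$. It remains to prove that $\pi(\delta)=\delta$. Write $\pi=\pi(\delta)$.

We have $b_\pi\in\mathbf U_0\subseteq U(\mathfrak u_\ell)U(\mathfrak u_r)$. Since $X_\pi$ occurs in $b_\pi$, Lemma 2.5 shows that $\pi$ is a parameter. Taking $\gamma=\delta$ in (5.7) gives $p_{\delta,\pi}(1)>0$. So $\pi$ and $\delta$ have the same weight, and $\pi\le\delta$.

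Next we show that $\pi\in\mathcal T$. By fact 3 of §2-b, $b_\pi^*$ is positive on a word $\mathbf j_\ell\mathbf j_r$, where the weight of $\mathbf j_\ell$ is the sum of the roots of the even symbols of $\pi$. Since $f_\delta=\sum_{\pi'}p_{\delta,\pi'}(1)b^*_{\pi'}$, the function $f_\delta$ is also positive on this word. So the word is a shuffle of words occurring in the factors of $f_\delta$.

Every word of an odd factor begins with $r_\pm$, and these letters do not occur in $\mathbf j_\ell$. Hence $\mathbf j_\ell$ uses only letters from the even factors of $f_\delta$. In particular, its inner letters are less than $N_0$. So the even exponents of $\pi$ are at most $N_0$.

The coefficient of $\alpha_{N_0}$ in the weight of a parameter counts its even exponents $>N_0$ together with its odd exponents $\le N_0$. For $\delta$ this coefficient is $n$. So the odd exponents of $\pi$ are at most $N_0$ too.

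Thus $\delta\mapsto\pi(\delta)$ is an injective map from the finite poset $\mathcal T$ to itself, with $\pi(\delta)\le\delta$. Such a map is the identity. ∎

**§5-d. Consequences.** The proof has established more than the multiplicities.

**Theorem 5.8.** *For $N\geq\max(2,N_0+m+n)$ there is an isomorphism*
$$\operatorname{End}_{\mathcal H}\Big(\bigoplus_{\delta\in\mathcal T}P(\delta)\Big)\cong\operatorname{End}_{\mathcal C'}\Big(\bigoplus_{\delta\in\mathcal T}P'(\delta)\Big)$$
*matching the summands. In particular, this algebra is the completion of a non-negatively graded algebra that is semisimple in degree zero.*

Suppose that $L(\delta)$ occurs in $M(\gamma)$ and $\delta\neq\gamma$. Then either $\delta$ has smaller top degree than $\gamma$, or it has the same top degree and a smaller Langlands exponent. By the Main Theorem and a Berezinian twist, the least exponent of $\delta$ is at most that of $\gamma$. So the multiplicity matrix is unitriangular for a partial order with finite intervals, and it can be inverted.

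**Corollary 5.9.** *Let $(l_{\delta,\gamma})$ be the inverse of the multiplicity matrix given by the Main Theorem. As a character of $GL(m,\mathbb R)\times GL(n,\mathbb R)$,*
$$\operatorname{ch}L(\delta)=\operatorname{ch}\Lambda(\mathfrak g_{-1})\cdot\sum_\gamma l_{\delta,\gamma}\operatorname{ch}\Big(I(\gamma_0)|\det|^{\frac{m-1}2}\boxtimes I(-\gamma_1)|\det|^{\frac{n+1}2-m}\Big).$$
*Each infinitesimal character of the even group receives only finitely many contributions.*

**§5-e. Arbitrary exponents.** Choose a representative $c$ of each coset of $\mathbb Z$ in $\mathbb C$. Put $\chi(c+k,\eta)=|x|^c\chi(k,\eta)$. Define $D(a,b)$ for $a-b\in\mathbb Z_{>0}$ by the same twist, and order the factors of $I(\gamma)$ by real parts. The modules $L(\gamma)$ then exhaust the irreducibles in $\mathcal H$.

Let $\gamma^c$ be the integral parameter obtained from the symbols of $\gamma$ in the coset $c$ by subtracting $c$. It is a parameter for some smaller supergroup.

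**Theorem 5.10.** *The multiplicity $[M(\gamma):L(\delta)]$ is zero unless $\gamma^c$ and $\delta^c$ have the same sizes for every $c$. In that case it equals $\prod_c[M(\gamma^c):L(\delta^c)]$.*

*Proof.* After a Berezinian twist, we may assume that the exponents of $\delta$ lie in sets $c+[0,N_0]$. Take $N$ large, and replace $\Gamma$ by the disjoint union of one copy for each coset that occurs. The PBW and canonical bases are the tensor products of those for the components. So it suffices to prove the Main Theorem for this graph.

The content of a sequence now also records cosets. A sequence is initial if every exponent is at the appropriate end of its own interval. It is special if its exponents are distinct, the real parts of the even ones weakly decrease, the real parts of the odd ones weakly increase, and within each coset the even exponents lie below the odd ones.

No functor changes the coset of an exponent. So Sections 2–4 and Lemmas 5.1, 5.2 and 5.5 apply coset by coset. In Lemma 5.4, dominance is taken with respect to real parts.

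Lemma 5.3 needs two further remarks. First, a principal series whose exponents are pairwise equal or incongruent modulo $\mathbb Z$ is irreducible [SV]. Second, two of these with the same $k$ but different contents correspond to different maximal ideals of $\operatorname{End}(Y_k)$. So the completion $P$ still has only one composition factor up to isomorphism. The argument of §5-c is unchanged. ∎

**§5-f. Conjectures.** I end with two expectations, neither of which is proved here.

For the complex supergroup $GL(m|n,\mathbb C)$ there are two commuting families of translation functors. I expect the Main Theorem to hold with $\Gamma$ replaced by a cycle, formed from two chains of inner vertices joined by one outer vertex at each end.

For $Q(n,\mathbb R)$ with integral exponents, the natural module of type $B$ from [B2] should replace the natural module of type $A$ and its dual. I conjecture that Theorem 5.8 then holds, up to Clifford twists, for the quiver Hecke superalgebra of the diagram with a fork at one end and an odd short root at the other. In view of Tsuchioka's examples, one should not expect a canonical basis to give the multiplicities in that case.

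The unitary and quaternionic real forms of $GL(m|n)$ are not covered by the present method.
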